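\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}{Set-up}
\newtheorem*{question}{Question}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}

\title{Number of points of a nonsingular hypersurface\\
of large degree over a prime field}
\author{Claude}
\date{Autonomous unpublished manuscript}

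\begin{document}
\maketitle

\begin{abstract}
A nonsingular hypersurface of degree $d$ in $\PP^n$ over a prime field $\F_p$
is shown to have
$O_n\bigl(p^{n-1}+d^{\frac{2n}{n+1}}p^{\frac{n(n-1)}{n+1}}\bigr)$
rational points. This extends the St\"ohr--Voloch bound for plane curves
to every dimension. It saves a power of $p$ over the bounds of Deligne and of
Homma and Kim whenever $d=p^{\alpha}$ with $\frac{n-1}{2n}<\alpha<1$.
We also give versions for singular hypersurfaces and for arbitrary projective
varieties.
\end{abstract}

\section{Introduction}

A hypersurface of degree $d$ in $\PP^n$ over $\F_q$ has at most about
$dq^{n-1}$ rational points \cite{ser1991}. Homma and Kim lowered the leading
term to $(d-1)q^{n-1}$ in the absence of linear components \cite{hom-kim2013}.
For nonsingular hypersurfaces with $n$ odd they refined the lower order terms,
and showed that their bound is attained only for $d=2$, $\sqrt q+1$ and $q+1$
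\cite{hom-kim2017}; for $n=4$ see Datta \cite{dat2019}.
Over a prime field $\F_p$ only the two extreme degrees are left, and one
wants to know how many points there can be for the degrees in between.
Deligne's theorem \cite{del1974} answers this for small $d$. But its error
term, about $d^np^{(n-1)/2}$, exceeds the main term once $d>p^{(n-1)/2n}$, and
exceeds $dp^{n-1}$ once $d>\sqrt p$.

For curves, the theory of St\"ohr and Voloch \cite{sto-vol1986} takes over at
the point where Weil's bound loses its strength: an absolutely irreducible
affine plane curve of degree $d<p$ has at most
\begin{equation}\label{SV}
3p+4d^{4/3}p^{2/3}
\end{equation}
points over $\F_p$ (Voloch \cite{vol1989}; see \cite{gar-vol1988} for Fermat
curves, and \cite[Lemma~2.1]{ost2022} for this formulation).
Voloch \cite{vol2003} adapted the approach to nonsingular surfaces in $\PP^3$
with $2<d<p$, and obtained the bound $\frac16d(d+p-1)(d+2p-2)+m(p+1)$, where
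$m$ is the number of $\F_p$-lines. Aubry and Voloch \cite{aub-vol2026} recently
improved the contribution of the lines, under a multiplicity hypothesis.
These bounds for surfaces are still of order $dp^2$.
Applying (\ref{SV}) to plane sections can save at most the factor
$(d/p)^{1/3}$, however large the dimension is.

\vskip 6pt

Throughout, $q$ is a power of the prime $p$, and $\Fb$ is an algebraic closure
of $\F_q$. We write $N_q(X)$ for the number of $\F_q$-points of $X$, and
$\theta_q(m)=N_q(\PP^m)$. The singular locus $\Sing X$ of a hypersurface
$X=\{F=0\}$ is the set of $\Fb$-points at which $F$ and all its partial
derivatives vanish, and $\dim\emptyset=-1$. The notation $U\ll V$ means
$U\le CV$ with an effective constant $C$ depending only on $n$, unless
something else is indicated.

Our aim is the following extension of (\ref{SV}) to all dimensions.

\begin{theorem}\label{main}
Let $n\ge2$, and let $X$ be a nonsingular hypersurface of degree $d$ in $\PP^n$
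over the prime field $\F_p$. Then
\[
N_p(X)\ll p^{n-1}+dp^{n-1}\Bigl(\frac dp\Bigr)^{\frac{n-1}{n+1}}
=p^{n-1}+d^{\frac{2n}{n+1}}p^{\frac{n(n-1)}{n+1}} .
\]
\end{theorem}

Thus a nonsingular surface in $\PP^3$ has $O(p^2+d^{3/2}p^{3/2})$ points, and
the factor saved over the bound of Homma and Kim approaches $d/p$ as $n$ grows.
The second term overtakes the first exactly at $d=p^{(n-1)/2n}$, as Deligne's
error term does, and from there on it is the smaller of the two error terms.

Theorem~\ref{main} is the case $k=n-1$ of the next statement.

\begin{theorem}\label{singular}
Let $1\le k\le n-1$, and let $X$ be a hypersurface of degree $d$ in $\PP^n$
over $\F_p$ with $\dim\Sing X\le n-k-2$. Then
\[
N_p(X)\ll p^{n-1}+dp^{n-1}\Bigl(\frac dp\Bigr)^{\frac{k}{k+2}} .
\]
\end{theorem}

Say that a projective variety $V$ is \emph{covered by curves of degree
$<\gamma$} if every $\Fb$-point of some dense open subset lies on a curve in
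$V$ of degree $<\gamma$. Such curves are the only obstruction to our bound,
with no hypothesis on the singularities or on the codimension.

\begin{theorem}\label{general}
Let $V$ be an absolutely irreducible projective variety of dimension $r\ge1$
and degree $d$ over $\F_p$, and let $\gamma\ge1$. If $V$ is not covered by
curves of degree $<\gamma$, then
\[
N_p(V)\ll dp^{r}\Bigl(\frac1\gamma+\Bigl(\frac dp\Bigr)^{\frac r{r+2}}\Bigr),
\]
where the implied constant depends only on $r$.
\end{theorem}

As an application, the bound of Heath-Brown and Konyagin \cite{hea-kon2000}
for the additive energy of the values of $x^d$ holds for every polynomial of
degree $d$ (Corollary~\ref{energy}).

\begin{remark}
\begin{enumerate}[(i)]
\item With $t=p/d$, the second term in Theorem~\ref{main} is
$d^n\,t^{n(n-1)/(n+1)}$. The exponent of $t$ is that of Andrews' bound
\cite{and1963} for lattice points on a strictly convex hypersurface in
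$\mathbb R^n$ dilated by $t$; the case $n=2$ is due to Jarn\'{\i}k
\cite{jar1926}. This analogy guided the proof, but is not used in it.
\item The theorem fails over $\F_{p^2}$, because of the Hermitian
hypersurfaces. A version over every $\F_q$ is Theorem~\ref{allq}.
\item We make no attempt to get good constants, so nothing new is claimed when
$p/d$ is bounded. Sharpness is discussed in the last section.
\end{enumerate}
\end{remark}

The proof has two parts. Section~3 bounds $N_q(X)$ in terms of the largest
order of contact of a hypersurface of degree $b$ with $X$ at its generic point.
The auxiliary functions there are of the kind used by Stepanov \cite{ste1969},
Bombieri \cite{bom1974}, and St\"ohr and Voloch. In dimension at least two, one
cannot finish by counting the zeros of a single function. We count linear
conditions instead, and we treat the points at which the functions for one $b$
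degenerate by means of the functions for a smaller $b$.
Sections~4 and~5 bound the order of contact. We differentiate with respect to
the point of contact, an idea of Ein, K\"uchle and Lazarsfeld \cite{ekl1995}
(see also \cite{kuc-ste1996}), and use a chain of ideals as in the work of
Philippon \cite{phi1986} and Faltings \cite{fal1991}. Those arguments are in
characteristic $0$. We exclude inseparability by comparing degrees over the
function field $K$ of $X$ and over $K^p$.

\section{Preliminary}

\subsection{Degrees}

Let $E$ be any field and $E[z]=E[z_1,\dots,z_n]$. The dimension of a prime
ideal $\fp$ of $E[z]$ is that of $E[z]/\fp$. Its degree is that of the closure
of $\operatorname{Spec}E[z]/\fp$ in $\PP^n_E$, read off from the Hilbert
polynomial over $E$. The next two lemmas are well known
(compare \cite{cha1989} and \cite{phi1986}). We include proofs because we shall
need them over imperfect fields.

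\begin{lemma}\label{hilbert}
Let $\fp$ be a prime ideal of $E[z]$ of dimension $s$. The polynomials of
degree $\le D$ span a subspace of $E[z]/\fp$ of dimension at most
$\deg\fp\cdot\binom{D+s}{s}$.
\end{lemma}

\begin{proof}
We show $h^0(\mathcal Z,\cO(D))\le\deg\mathcal Z\cdot\binom{D+s}{s}$ for every
integral closed subscheme $\mathcal Z\subset\PP^n_E$ of dimension $s$. This is
clear for $s=0$. For $s\ge1$, let $\mathcal Z'$ be the section of $\mathcal Z$
by the hyperplane $\sum t_iz_i=0$, over the rational function field
$E(t_0,\dots,t_n)$. It is the generic fibre over $\mathbb A^{n+1}$ of a vector
bundle on $\mathcal Z$. So it is integral, of dimension $s-1$, and of the same
degree as $\mathcal Z$. Since $h^0(\mathcal Z,\cO(-1))=0$, we have
$h^0(\mathcal Z,\cO(D))\le\sum_{i=0}^Dh^0(\mathcal Z',\cO(i))$, and induction
on $s$ applies.
\end{proof}

\begin{lemma}\label{bezout}
Suppose $E$ is infinite. Let $I\subset E[z]$ be generated by polynomials of
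degree $\le b$, and let $\fp$ be a minimal prime of $I$, of height $c$. Then
$\deg\fp\cdot\length(E[z]_\fp/I_\fp)\le b^c$.
\end{lemma}

\begin{proof}
Suitable $E$-linear combinations $Q_1,\dots,Q_c$ of the generators form a
system of parameters, and hence a regular sequence, in $E[z]_\fp$. The ideal
$J_i=(Q_1,\dots,Q_i)E[z]_\fp\cap E[z]$ is unmixed of height $i$, and $Q_{i+1}$
is not a zero divisor modulo $J_i$. B\'ezout's theorem gives
$\deg J_{i+1}\le b\deg J_i$, where components are counted with their lengths.
Finally $J_c$ is $\fp$-primary and $(J_c)_\fp\subset I_\fp$.
\end{proof}

We also use the following bound \cite[Proposition~12.1]{gho-lac2002}, valid for
every projective algebraic set $\mathcal Z$ of pure dimension over $\F_q$:
\begin{equation}\label{trivial}
N_q(\mathcal Z)\le\deg\mathcal Z\cdot\theta_q(\dim\mathcal Z).
\end{equation}

\subsection{The coordinate ring}

\begin{setup}\label{setup1}
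Let $X\subset\PP^n$ be a reduced and absolutely irreducible hypersurface over
$\F_q$ of degree $d$, with $2\le d<p$. Put $r=n-1$. Fix one of the $n+1$
standard affine charts, and let $f\in\F_q[x_1,\dots,x_n]$ be the equation of
$X$ there. Since $d<p$, we may number the variables so that
$\partial f/\partial x_n\ne0$. Let
\[
R=\Fb[x_1,\dots,x_n]/(f),\qquad K=\operatorname{Frac}R .
\]
Let $\xi_i\in R$ be the class of $x_i$, so that $\xi=(\xi_1,\dots,\xi_n)$ is
the generic point of $X$. Let $g\in R$ be the class of
$\partial f/\partial x_n$, which is nonzero. Let $R_D\subset R$ be the image of
the polynomials of degree $\le D$, with $R_D=0$ for $D<0$. Finally let
$S=\{a\in\F_q^n\mid f(a)=0\}$.
\end{setup}

\begin{lemma}\label{dimR}
\begin{enumerate}[\rm(i)]
\item If $D\ge2d$, then $dD^{n-1}\ll\dim R_D\ll dD^{n-1}$.
\item If $H\in R_\Delta$ is nonzero and $D\ge0$, then $R_D\cap HR$ has
codimension at most $\Delta d(D+1)^{n-2}$ in $R_D$.
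\end{enumerate}
\end{lemma}

\begin{proof}
We have $\dim R_D=\sum_{i=0}^{\min(d-1,D)}\binom{D-i+n-1}{n-1}$. This gives
(i), and also $\dim R_D-\dim R_{D-1}\le d(D+1)^{n-2}$. As $R$ is a domain,
$R_D\cap HR$ contains the subspace $HR_{D-\Delta}$ of dimension
$\dim R_{D-\Delta}$, and (ii) follows.
\end{proof}

\subsection{Expansion at the generic point}

The elements $\xi_1,\dots,\xi_r$ form a separating transcendence basis of $K$
over $\Fb$. Let $\partial_1,\dots,\partial_r$ be the commuting derivations of
$K$ with $\partial_i\xi_j=\delta_{ij}$ for $j\le r$. They act on polynomials
and on power series over $K$ through the coefficients.

Let $u=(u_1,\dots,u_r)$. By Hensel's lemma there is a unique
$\varphi\in R[1/g][[u]]$ without constant term such that
\[
\zeta=(\xi_1+u_1,\dots,\xi_r+u_r,\ \xi_n+\varphi)
\]
satisfies $f(\zeta)=0$. For $P\in K[z]=K[z_1,\dots,z_n]$, put
$\widehat P=P(\zeta)\in K[[u]]$, and let $\ord P$ be the order of this series.
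It is the order of vanishing of $P$ on $X_K$ at the point $\xi$.

\begin{lemma}\label{expansion}
\begin{enumerate}[\rm(i)]
\item $\ord(\partial_iP)\ge\ord P-1$ for all $P\in K[z]$.
\item If $P$ has degree $\le b$ and coefficients in $R_A$, then the coefficient
of $u^\alpha$ in $g^{2|\alpha|}\widehat P$ lies in $R_{A+b+2|\alpha|d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The derivation $\partial_i-\partial/\partial u_i$ of $K[[u]]$ kills
$\zeta_1,\dots,\zeta_r$. Applying it to $f(\zeta)=0$ shows that it kills
$\zeta_n$ as well. Hence
$\widehat{\partial_iP}=(\partial_i-\partial/\partial u_i)\widehat P$.

(ii) Write $f(\xi+w)=\sum_{\beta\ne0}f_\beta w^\beta$ with $f_\beta\in R_d$
and $\beta=(\beta',\beta_n)$. Substitute $u_i=g^2U_i$ and $\varphi=gW$. Then
$f(\zeta)=0$ becomes
\[
W=-\sum_{\beta\ne0,\ \beta\ne(0,\dots,0,1)}
f_\beta\,g^{2|\beta'|+\beta_n-2}\,U^{\beta'}W^{\beta_n}.
\]
By induction on $|\alpha|$, the coefficient of $U^\alpha$ in $W$ lies in
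$R_{(2|\alpha|-1)d}$, because
\[
d+(2|\beta'|+\beta_n-2)d+(2|\alpha|-2|\beta'|-\beta_n)d=(2|\alpha|-1)d .
\]
So the coefficient of $U^\alpha$ in each $\zeta_i$ lies in
$R_{1+2|\alpha|d}$, and the assertion follows.
\end{proof}

\section{A bound involving the order of contact}

\begin{definition}
Under Set-up~\ref{setup1}, the \emph{order of contact} $\mu(b)$ is the
supremum of $\ord P$ over all nonzero $P\in K[z]$ of degree $\le b$.
\end{definition}

A count of constants shows that $\mu(b)\gg b^{1+1/(n-1)}$. An upper bound of a
similar shape has the following consequence. In this section, implied constants
may depend on $\Lambda$ as well as on $n$.

\begin{theorem}\label{counting}
Under Set-up~{\rm\ref{setup1}}, let $1\le k\le n-1$, $\Lambda\ge1$ and
$1\le B\le q/d$. Suppose that $\mu(b)\le\Lambda b^{1+1/k}$ for all integers $b$
with $1\le b\le B$. Then
\[
|S|\ll\frac{dq^{n-1}}{B}+d^2q^{n-2}B^{2/k}.
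\]
\end{theorem}

\begin{notation}
We keep the hypotheses of the theorem, and fix an integer $b$ with
$1\le b\le B$. Put
\[
m=m_b=\lfloor\Lambda b^{1+1/k}\rfloor+1,\qquad A=md .
\]
Let $\Sigma$ be the $\Fb$-vector space of polynomials in $z$ of degree $\le b$
with coefficients in $R_A$, and let
$\Sigma^j=\{P\in\Sigma\mid\ord P\ge j\}$. Then $\Sigma^m=0$.

For $j<m$ and $P\in\Sigma^j$, let $\operatorname{in}_jP$ be $g^{2j}$ times the
homogeneous part of degree $j$ of $\widehat P$. By Lemma~\ref{expansion}\,(ii),
it is a form in $u$ with coefficients in $R_{4A}$. These forms make up an
$\Fb$-vector space $\mathcal F_j\cong\Sigma^j/\Sigma^{j+1}$. For $a\in S$, let
$\mathcal F_j(a)\subset\Fb[u]$ be the space obtained by evaluating their
coefficients at $a$, and put
\[
e_b(a)=\sum_{j<m}\dim\mathcal F_j(a).
\]
\end{notation}

\begin{lemma}\label{divisor}
There is a nonzero $G_b\in R_{4A}$ such that $e_b(a)\gg b^n$ for every $a\in S$
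with $G_b(a)\ne0$.
\end{lemma}

\begin{proof}
Put $e=\dim\Sigma/\dim R_{4A}$. Since $\dim\Sigma=\binom{b+n}{n}\dim R_A$,
Lemma~\ref{dimR}\,(i) gives $e\gg b^n$. Let $T=\{a\in S\mid e_b(a)<e\}$, and
suppose that no nonzero element of $R_{4A}$ vanishes on $T$. Then there is a
subset $T'\subset T$ of cardinality $\dim R_{4A}$ with the same property. So
$\mathcal F_j$ injects into $\bigoplus_{a\in T'}\mathcal F_j(a)$, and
\[
\dim\Sigma=\sum_{j<m}\dim\mathcal F_j\le\sum_{a\in T'}e_b(a)
<e\dim R_{4A}=\dim\Sigma,
\]
which is absurd. Take for $G_b$ a nonzero element of $R_{4A}$ vanishing on $T$.
\end{proof}

Now Frobenius enters. For $P\in\Sigma$, put
\[
P^*=P(\xi_1^q,\dots,\xi_n^q)\in R_{A+bq};
\]
the coefficients of $P$ are left unchanged. If $a\in S$ and $g(a)\ne0$, then
the local ring $(\cO_a,\fm_a)$ of $R$ at $a$ is regular, with parameters
$v_i=\xi_i-a_i$ for $i\le r$.

\begin{lemma}\label{frobenius}
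Let $a\in S$ with $g(a)\ne0$, and let $P\in\Sigma^j$. Then $P^*\in\fm_a^j$.
Its class in $\fm_a^j/\fm_a^{j+1}$ is obtained from
$(-1)^jg^{-2j}\operatorname{in}_jP$ by evaluating the coefficients at $a$ and
replacing $u$ by $v$.
\end{lemma}

\begin{proof}
The substitution $u_i\mapsto\xi_i^q-\xi_i=v_i^q-v_i$ defines a homomorphism
from $R[1/g][[u]]$ to the completion of $\cO_a$. It sends $\zeta$ to
$(\xi_1^q,\dots,\xi_r^q,w)$, where $w$ is a root of
$f(\xi_1^q,\dots,\xi_r^q,\,\cdot\,)$ congruent to $a_n$. Since $f$ is defined
over $\F_q$, the element $\xi_n^q$ is also such a root. As $g(a)\neq0$, the two
roots coincide. So the homomorphism sends $\widehat P$ to $P^*$, and it sends
$u_i$ to $-v_i$ modulo $\fm_a^2$.
\end{proof}

For $a\in S$, let $\chi_a=\prod_{i=1}^n\bigl(1-(\xi_i-a_i)^{q-1}\bigr)\in
R_{nq}$. It takes the value $1$ at $a$ and the value $0$ at the other points of
$S$.

\begin{lemma}\label{conditions}
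Let $T\subset S$ be a set of points at which $gG_b$ does not vanish.
\begin{enumerate}[\rm(i)]
\item $|T|\ll dq^{n-1}/b$.
\item If a nonzero $H\in R_\Delta$ vanishes on $T$, then
$|T|\ll\Delta m\,dq^{n-2}/b^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $D=nq+A+bq$. Since $A\ll b^2d\le bq$, we have $D\ll bq$. We claim that the
natural map
\[
\rho:R_D\longrightarrow\bigoplus_{a\in T}\cO_a/\fm_a^m
\]
has rank at least $\sum_{a\in T}e_b(a)$.

For each $a\in T$ and $j<m$, choose elements $P_{a,j,i}\in\Sigma^j$ whose forms
$\operatorname{in}_jP_{a,j,i}$ specialize at $a$ to a basis of
$\mathcal F_j(a)$. Consider a nontrivial linear combination of the elements
$\chi_aP^*_{a,j,i}\in R_D$. Let $j_0$ be the least $j$ that occurs with a
nonzero coefficient, say for the point $a_0$. By Lemma~\ref{frobenius}, each
$P^*_{a,j,i}$ lies in $\fm_{a_0}^j$, whatever $a$ is. Hence all terms with
$j>j_0$, and all terms with $a\ne a_0$, lie in $\fm_{a_0}^{j_0+1}$. By the same
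lemma, the elements with $(a,j)=(a_0,j_0)$ are linearly independent modulo
$\fm_{a_0}^{j_0+1}$. So the combination is not in the kernel of $\rho$, which
proves the claim.

By Lemma~\ref{divisor}, the rank of $\rho$ is therefore $\gg|T|b^n$. It is at
most $\dim R_D\ll d(bq)^{n-1}$, which gives (i). In the situation of (ii), the
kernel of $\rho$ contains $R_D\cap H^mR$. So the rank is
$\ll\Delta m\,d(bq)^{n-2}$ by Lemma~\ref{dimR}\,(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counting}]
Let $b_0$ be the largest power of $2$ not exceeding $B$. We use the functions
$G_b$ for $b=1,2,4,\dots,b_0$.

The function $gG_1$ is nonzero and lies in $R_\Delta$ with $\Delta\ll d$. The
$\chi_a$ belonging to its zeros $a\in S$ are linearly independent modulo
$gG_1R$. By Lemma~\ref{dimR}\,(ii), there are $\ll d^2q^{n-2}$ such zeros.

To each of the other points $a\in S$, attach the largest $b$ in our list with
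$G_b(a)\ne0$. Let $T_b$ be the set of points to which $b$ is attached.
Lemma~\ref{conditions}\,(i) gives $|T_{b_0}|\ll dq^{n-1}/B$. For $b<b_0$, the
function $G_{2b}$ vanishes on $T_b$. So Lemma~\ref{conditions}\,(ii), with
$\Delta=4m_{2b}d$, gives
\[
|T_b|\ll d^2q^{n-2}\,\frac{m_bm_{2b}}{b^2}\ll d^2q^{n-2}b^{2/k}.
\]
Summing this geometric progression completes the proof.
\end{proof}

\section{Estimate of the order of contact (the first step)}

We keep Set-up~\ref{setup1}. Let $\fm=(z_1-\xi_1,\dots,z_n-\xi_n)\subset K[z]$.
From now on $f$ is regarded as the element $f(z)$ of $K[z]$; note that
$\partial_if=0$, since its coefficients are constants.

\begin{definition}
Let $\fp$ be a prime ideal of $K[z]$, and let $L$ be the residue field of
$\cO=K[z]_\fp$. We denote by $\sigma(\fp)$ the rank of the $L$-linear map
\[
\fp\cO/\fp^2\cO\longrightarrow L^r,\qquad
h\longmapsto(\partial_1h,\dots,\partial_rh)\bmod\fp .
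\]
\end{definition}

This rank is at most the height of $\fp$. It counts the normal directions in
which the variety defined by $\fp$ moves when $\xi$ moves on $X$. The goal of
this section is to show that a high order of contact produces a subvariety of
$X$ of small degree through $\xi$.

\begin{theorem}\label{subvariety}
Let $b$ and $\kappa$ be integers with
\[
1\le b\le d,\qquad n!\,bd<p,\qquad nb\le\kappa<p .
\]
If $\mu(b)>n\kappa$, then there is a prime ideal $\fp$ of $K[z]$, of some
height $c\ge1$, such that
\[
f\in\fp\subset\fm,\qquad\sigma(\fp)=c-1,\qquad
\deg\fp\le\frac{(c-1)!\,b^c}{\kappa^{c-1}}\le b .
\]
\end{theorem}

\begin{lemma}\label{upper}
Under the hypotheses of the theorem, there is a prime ideal $\fp\subset\fm$ of
height $c\ge1$ with $\deg\fp\le\sigma!\,b^c/\kappa^\sigma$, where
$\sigma=\sigma(\fp)$.
\end{lemma}

\begin{proof}
Choose $P\ne0$ of degree $\le b$ with $\ord P>n\kappa$. For $0\le j\le n$, let
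$I_j$ be the ideal generated by the $\partial^\alpha P$ with
$|\alpha|\le j\kappa$. These generators have degree $\le b$, and they lie in
$\fm$ by Lemma~\ref{expansion}\,(i). The heights of the $n+1$ ideals
$I_jK[z]_\fm$ are nondecreasing and lie between $1$ and $n$. So for some $j$,
the $j$-th and the $(j+1)$-st have the same height $c$. Choose a prime $\fp$ of
height $c$ with $I_{j+1}\subset\fp\subset\fm$. It is a minimal prime of $I_j$.

After renumbering the $\partial_i$, we can find $h_1,\dots,h_\sigma\in\fp\cO$
with $\partial_ih_l\equiv\delta_{il}$ modulo $\fp\cO$ for $i,l\le\sigma$. Let
$y=(y_1,\dots,y_\sigma)$ be new variables. Since $\kappa<p$, Taylor's formula
defines a ring homomorphism
\[
\tau:\cO\longrightarrow L[y]/(y)^{\kappa+1},\qquad
\tau(h)=\sum_{\alpha\in\mathbb N^\sigma,\ |\alpha|\le\kappa}
(\partial^\alpha h\bmod\fp)\,\frac{y^\alpha}{\alpha!}.
\]
It is surjective, because it is so modulo $(y)$ and $\tau(h_l)\equiv y_l$
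modulo $(y)^2$. It kills the generators of $I_j$, because
$I_{j+1}\subset\fp$. Therefore
\[
\length(\cO/I_j\cO)\ge\binom{\kappa+\sigma}{\sigma}
\ge\frac{\kappa^\sigma}{\sigma!},
\]
and Lemma~\ref{bezout} gives the assertion.
\end{proof}

In characteristic $0$ one would now conclude $\sigma\ge c-1$ from generic
smoothness. The next two lemmas replace this argument. Recall that the
monomials $\xi_1^{\alpha_1}\cdots\xi_r^{\alpha_r}$ with $0\le\alpha_i<p$ form a
basis of $K$ over $K^p$.

\begin{lemma}\label{lower}
Let $\fq\subset\fm\cap K^p[z]$ be a prime ideal of $K^p[z]$ of dimension $s$.
Then $\deg\fq\ge p^{r-s}/r!$.
\end{lemma}

\begin{proof}
Evaluation at $\xi$ is a $K^p$-linear map $K^p[z]/\fq\to K$. It sends the
monomials of degree $\le p-1$ in $z_1,\dots,z_r$ to linearly independent
elements. By Lemma~\ref{hilbert},
\[
\frac{p^r}{r!}\le\binom{p-1+r}{r}\le\deg\fq\cdot\binom{p-1+s}{s}
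\le\deg\fq\cdot p^s. \qedhere
\]
\end{proof}

\begin{lemma}\label{descent}
Let $\fp$ be a prime ideal of $K[z]$ and let $\fp_0=\fp\cap K^p[z]$. Then
$\fp_0$ has the same dimension as $\fp$, and
$\deg\fp_0=p^{\sigma(\fp)}\deg\fp$.
\end{lemma}

\begin{proof}
Let $Z\subset\PP^n_K$ and $Z_0\subset\PP^n_{K^p}$ be the corresponding integral
schemes, with function fields $L$ and $L_0$. The morphism $Z\to Z_0$ is finite,
surjective and compatible with $\cO(1)$. As a scheme over $K^p$, $Z$ has degree
$p^r\deg\fp$. Hence
\[
p^r\deg\fp=[L:L_0]\deg\fp_0 .
\]
Since $L^p\subset L_0$, we have $[L:L_0]=p^e$, where $e$ is the dimension over
$L$ of the space of $L_0$-derivations of $L$. The derivations $K[z]\to L$ that
vanish on $K^p[z]$ are the combinations $\sum\lambda_i\partial_i$ with
$\lambda_i\in L$. Such a combination induces a derivation of $L$ exactly when
it kills $\fp$. So $e=r-\sigma(\fp)$.
\end{proof}

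\begin{proof}[Proof of Theorem~\ref{subvariety}]
Take $\fp$ as in Lemma~\ref{upper}. Put $\delta=\deg\fp$ and $s=n-c$, so that
$r-s=c-1$. Since $\kappa\ge nb$,
\begin{equation}\label{deltaupper}
\delta\le\frac{\sigma!\,b^c}{\kappa^\sigma}
\le\frac{\sigma!}{n^\sigma}\,b^{c-\sigma}\le b^{c-\sigma}.
\end{equation}

\emph{Step 1: $\sigma=c-1$.}
If $\sigma=c$, then (\ref{deltaupper}) gives $\delta\le c!/n^c<1$, which is
impossible. Suppose that $e=c-\sigma\ge2$. Lemmas~\ref{lower}
and~\ref{descent} give $p^\sigma\delta\ge p^{c-1}/r!$. Together with
(\ref{deltaupper}), this yields
\[
p^{e-1}\le r!\,\delta\le r!\,b^e\le(r!\,b^2)^{e-1}.
\]
This contradicts $p>n!\,bd\ge r!\,b^2$. So $\sigma=c-1$, and
(\ref{deltaupper}) is the asserted bound for the degree.

\emph{Step 2: $f\in\fp$.}
Suppose not. We have $f\in\fm\cap K^p[z]$ and $f\notin\fp_0$. Choose a minimal
prime $\fq$ of $\fp_0+(f)$ contained in $\fm\cap K^p[z]$. It has dimension
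$s-1$. By B\'ezout's theorem and Lemma~\ref{descent}, its degree is at most
$dp^{c-1}\delta$. On the other hand, $\deg\fq\ge p^c/r!$ by Lemma~\ref{lower}.
So $p\le r!\,d\delta\le r!\,db$, again a contradiction.
\end{proof}

\section{Estimate of the order of contact (continuation)}

It remains to see that the subvariety just found cannot exist when $X$ has few
singularities.

\begin{setup}\label{setup2}
In addition to Set-up~\ref{setup1}, let $\fp$ be a prime ideal of $K[z]$ of
height $c$ and degree $\delta<p$, with $f\in\fp$ and $\sigma(\fp)=c-1$. Let
$Z\subset X_K$ be the corresponding projective variety, $L$ its function field,
and $s=n-c$ its dimension.
\end{setup}

\begin{proposition}\label{gauss}
Under Set-up~{\rm\ref{setup2}}, if $s\ge\dim\Sing X+2$, then $d\le c\delta$.
\end{proposition}

\begin{proof}
We show that the Gauss map of $X$ is given on $Z$ by forms of degree
$c\delta-1$.

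Choose $s$ of the coordinates $z_j$ that form a transcendence basis of $L$ over
$K$. Each of the other $c$ coordinates satisfies an irreducible polynomial
relation with these $s$. Call the relations $h_1,\dots,h_c\in\fp$. Each $h_l$
defines the image of $Z$ under a coordinate projection. The affine coordinate
ring of this image is a subring of $K[z]/\fp$ of the same dimension, so
$\deg h_l\le\delta$ by comparison of Hilbert functions. Since $\delta<p$, the
derivative of $h_l$ with respect to its extra coordinate is nonzero, and it is
not in $\fp$ because $h_l$ is irreducible. Therefore the gradients of the $h_l$
with respect to $z$ are linearly independent over $L$, and the $h_l$ form a
basis of $\fp\cO/\fp^2\cO$. In this space, write
\begin{equation}\label{conormal}
f=\lambda_1h_1+\dots+\lambda_ch_c,\qquad\lambda_l\in L .
\end{equation}

Applying $\partial_i$ to (\ref{conormal}) gives
$\sum_l\lambda_l\,\partial_ih_l=0$ in $L$. The $r\times c$ matrix
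$(\partial_ih_l)$ has rank $c-1$ over $L$. So its kernel is spanned by a vector
$(M_1,\dots,M_c)$ of signed minors of size $c-1$, and these are polynomials of
degree $\le(c-1)\delta$. Thus $\lambda_l=\lambda M_l$ for some $\lambda\in L$.

Let $F$ and $H_l$ be the homogenizations of $f$ and $h_l$ with respect to a
variable $z_0$, of degrees $d$ and $\delta$. Applying $\partial/\partial z_j$
to (\ref{conormal}) gives, on the chart $z_0=1$,
\[
\frac{\partial F}{\partial z_j}
=\lambda\sum_{l=1}^cM_l\frac{\partial H_l}{\partial z_j}\quad\text{in }L
\]
for $1\le j\le n$. The same holds for $j=0$ by Euler's identity, since $F$ and
the $H_l$ vanish on $Z$. The left sides are not all zero, because
$Z\not\subset(\Sing X)_K$. Homogenizing the sums on the right, we get forms
$\Omega_0,\dots,\Omega_n$ of degree $c\delta-1$, not all zero on $Z$, which
define the same rational map $Z\dashrightarrow\PP^n$ as the partial derivatives
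of $F$.

Cut a component of $Z_{\overline K}$ by $s-1$ general hyperplanes. Since
$\dim\Sing X\le s-2$, we obtain a complete irreducible curve $C$ that avoids
$\Sing X$ and on which the $\Omega_j$ do not all vanish. Our map induces a
morphism from the normalization of $C$ to $\PP^n$. The pull-back of $\cO(1)$
has degree $(d-1)\deg C$, because the partial derivatives of $F$ have no common
zero on $C$. Computed from the $\Omega_j$, this degree is at most
$(c\delta-1)\deg C$. Hence $d\le c\delta$.
\end{proof}

\begin{corollary}\label{contact}
Under Set-up~{\rm\ref{setup1}}, let $b\ge1$ be an integer with $n!\,bd<p$.
Suppose that either
\begin{enumerate}[\rm(i)]
\item $1\le k\le n-1$, $\dim\Sing X\le n-k-2$ and $nb<d$; or
\item $k=n-1$, and $X$ is not covered by curves of degree $<b+1$.
\end{enumerate}
Then $\mu(b)\le2n^2b^{1+1/k}$.
\end{corollary}

\begin{proof}
In both cases $b<d$, since $X$ is covered by curves of degree $\le d$. Put
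$\kappa=\lceil nb^{1+1/k}\rceil$. Then $nb\le\kappa\le nb^2<p$. If the
conclusion fails, then $\mu(b)>n\kappa$. Theorem~\ref{subvariety} puts us in
Set-up~\ref{setup2}, with $\xi\in Z$, $\delta\le b$ and
\[
1\le\delta\le\frac{(c-1)!}{n^{c-1}}\;b^{\,1-(c-1)/k}.
\]
The right side is less than $1$ if $c-1\ge k$. Hence $c\le k$, that is,
$s\ge n-k$.

In case (i), we get $s\ge\dim\Sing X+2$. Proposition~\ref{gauss} gives
$d\le c\delta\le nb$, a contradiction.

In case (ii), we get $s\ge1$. Cutting $Z_{\overline K}$ by $s-1$ general
hyperplanes through $\xi$ gives a curve of degree $\le b$ in $X_{\overline K}$
through the generic point $\xi$. Spread this curve out over a variety
dominating $X$ and specialize. Then every point of a dense open subset of $X$
lies on a curve in $X$ of degree $\le b$, a contradiction.
\end{proof}

\section{Proof of the bounds}

We first state what the argument gives over an arbitrary finite field.

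\begin{theorem}\label{allq}
Let $n\ge2$, and let $X$ be a hypersurface of degree $d$ in $\PP^n$ over
$\F_q$, where $q$ is a power of $p$. Let $1\le B\le p/d$, and suppose that
either
\begin{enumerate}[\rm(i)]
\item $1\le k\le n-1$, $\dim\Sing X\le n-k-2$ and $B\le d$; or
\item $k=n-1$, and $X$ is reduced, absolutely irreducible and not covered by
curves of degree $<B$.
\end{enumerate}
Then
\[
N_q(X)\ll\frac{dq^{n-1}}{B}+d^2q^{n-2}B^{2/k}.
\]
\end{theorem}

\begin{proof}
In case (i), $X$ is reduced and absolutely irreducible, because
$\dim\Sing X\le n-3$. In case (ii), necessarily $B\le d$.
If $B\le2\cdot n!$, the assertion follows from (\ref{trivial}). Otherwise
$2\le d<p$, so that Set-up~\ref{setup1} applies. Every integer $b$ with
$1\le b\le B/(2\cdot n!)$ satisfies the hypotheses of
Corollary~\ref{contact}. Now apply Theorem~\ref{counting}, with $\Lambda=2n^2$
and with $B/(2\cdot n!)$ in place of $B$, to each of the $n+1$ standard charts.
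\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{singular}]
For $d\ge p$ the bound follows from (\ref{trivial}). For $d<p$, apply
Theorem~\ref{allq}\,(i) with $q=p$ and
$B=\min\{d,(p/d)^{k/(k+2)}\}$. Then
\[
\frac{dp^{n-1}}{B}\le p^{n-1}+dp^{n-1}\Bigl(\frac dp\Bigr)^{\frac k{k+2}},
\qquad
d^2p^{n-2}B^{2/k}\le dp^{n-1}\Bigl(\frac dp\Bigr)^{\frac k{k+2}}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
The hypothesis forces $\gamma\le d$. By (\ref{trivial}), we may assume
$2\le d<p$. We reduce to the case of a hypersurface.

Since $d\,\theta_p(r)<\theta_p(r+1)$, a variety of dimension $r$ and degree
$\le d$ in a projective space of dimension $>r$ misses some $\F_p$-point.
Projecting repeatedly from such points, we find linear forms
$\ell_0,\dots,\ell_r$ over $\F_p$ that define a finite morphism $V\to\PP^r$. It
has degree $d<p$, and so it is separable. Consider the $d-1$ embeddings of
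$\Fb(V)$ into its algebraic closure over $\Fb(\PP^r)$ other than the inclusion.
For each of them, the linear forms $\ell$ over $\F_p$ such that $\ell/\ell_0$
is fixed make up a proper subspace. Fewer than $p$ proper subspaces cannot
cover a vector space over $\F_p$, so some $\ell/\ell_0$ is a primitive element.

The morphism $\pi=(\ell_0:\dots:\ell_r:\ell)$ is then finite and birational
from $V$ onto a hypersurface $X\subset\PP^{r+1}$ of degree $d$. It is an
isomorphism over $X\setminus\Sing X$. The set $\pi^{-1}(\Sing X)$ lies in the
section of $V$ by a nonzero partial derivative of the equation of $X$. By
(\ref{trivial}),
\[
N_p(V)\le N_p(X)+d^2\theta_p(r-1).
\]
A curve in $X$ not contained in $\Sing X$ lifts to a curve in $V$ of the same
degree, so $X$ is not covered by curves of degree $<\gamma$. Apply
Theorem~\ref{allq}\,(ii) with $n=r+1$, $q=p$ and
$B=\min\{\gamma,(p/d)^{r/(r+2)}\}$. Since
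$d^2p^{r-1}\le dp^r(d/p)^{r/(r+2)}$, the theorem follows.
\end{proof}

\section{Supplementary}

\subsection{Comparison with earlier bounds}

For a nonsingular hypersurface $X\subset\PP^n$ of degree $d$, Deligne's theorem
\cite{del1974} gives
\[
|N_p(X)-\theta_p(n-1)|
\le\frac{d-1}{d}\bigl((d-1)^n-(-1)^n\bigr)p^{\frac{n-1}2}
\le d^np^{\frac{n-1}2}.
\]
Let $d$ be of size $p^\alpha$ with $\frac{n-1}{2n}<\alpha<1$. Deligne's bound,
the bound of Homma and Kim, and Theorem~\ref{main} then have the respective
exponents
\[
n\alpha+\frac{n-1}{2},\qquad \alpha+n-1,\qquad \frac{2n\alpha+n(n-1)}{n+1}.
\]
The third is smaller than the first by
$\frac{n(n-1)}{n+1}\bigl(\alpha-\frac{n-1}{2n}\bigr)$, and smaller than the
second by $\frac{n-1}{n+1}(1-\alpha)$. For $n\ge3$ it is also smaller than the
exponent $n-1+\frac{4\alpha-1}{3}$ suggested by applying (\ref{SV}) to plane
sections.

For $\alpha=\frac12$, both earlier bounds are of order $p^{n-1/2}$, whereas ours
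is of order $p^{n-1+1/(n+1)}$. Over a field of square order $q$, the Hermitian
hypersurface has degree $\sqrt q+1$ and about $q^{n-1/2}$ points. So
Theorem~\ref{main} would be false with $p$ replaced by $q$, and
Theorem~\ref{allq} would be false with the condition $B\le p/d$ replaced by
$B\le q/d$.

Theorem~\ref{main} has the right order at both ends of the range of degrees.
For $d\le\frac12p^{(n-1)/2n}$, this follows from Deligne's lower bound. If
$p>n$ and $d$ divides $p-1$, the nonsingular hypersurface
$X_1^d+\dots+X_n^d=nX_0^d$ has at least $d^n$ points, which matches the theorem
when $p/d$ is bounded. We do not know whether the bound is sharp in between,
even for $n=2$.

\subsection{Values of a polynomial}

\begin{corollary}\label{energy}
Let $\psi\in\F_p[x]$ be any polynomial of degree $d$ with $1\le d<p$, and let
$\ell\ge2$. The number of solutions in $\F_p^{2\ell}$ of
\[
\psi(x_1)+\dots+\psi(x_\ell)=\psi(x_{\ell+1})+\dots+\psi(x_{2\ell})
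\]
is $\ll p^{2\ell-1}+d^{2-1/\ell}p^{2\ell-2+1/\ell}$. Consequently the sums
$\psi(x_1)+\dots+\psi(x_\ell)$ take
$\gg\min\{p,(p/d)^{2-1/\ell}\}$ distinct values. The implied constants depend
only on $\ell$.
\end{corollary}

\begin{proof}
The case $d=1$ is clear. For $d\ge2$, the equation defines a hypersurface of
degree $d$ in $\PP^{2\ell}$. It has no singular point at infinity, because
$p\nmid d$. It has only finitely many affine singular points, because
$\psi'\ne0$. Apply Theorem~\ref{singular} with $n=2\ell$ and $k=2\ell-2$. The
second assertion follows from the first by the Cauchy--Schwarz inequality.
\end{proof}

Take $\ell=2$ and $\psi=x^d$ with $d\mid p-1$. The corollary then says that a
subgroup $G\subset\F_p^\times$ of order at most $p^{2/3}$ has additive energy
$O(|G|^{5/2})$, which is the theorem of Heath-Brown and Konyagin
\cite{hea-kon2000}. For subgroups, sharper bounds have since been obtained from
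the group structure; see for example \cite{shk2013}. An arbitrary polynomial
has no such structure.

\vskip 6pt

We close with a question. For diagonal hypersurfaces the answer is
affirmative, by the estimate of Bourgain, Glibichuk and Konyagin
\cite{bgk2006} for Gauss sums. The method of this paper does not reach it,
because the second term in Theorem~\ref{allq} is never smaller than
$d^2p^{n-2}$.

\begin{question}
Let $\varepsilon>0$, and let $n$ be large in terms of $\varepsilon$. Does every
nonsingular hypersurface of degree $d\le p^{1-\varepsilon}$ in $\PP^n$ over
$\F_p$ have $O_{n,\varepsilon}(p^{n-1})$ rational points?
\end{question}

\end{document}
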